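# Chordal Editing in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chordal Editing asks whether a graph can be made chordal by at most $k_1$ vertex deletions, $k_2$ edge deletions and $k_3$ edge additions. Cao and Marx solved it in time $2^{O(k\log k)}n^{O(1)}$, where $k=k_1+k_2+k_3$. We give a deterministic algorithm with running time $2^{O(k)}n^{O(1)}$. Such a bound was open even for Chordal Vertex Deletion. The same method gives a polynomial-time constant-factor approximation for Weighted Chordal Vertex Deletion.

## 1. Introduction

A *hole* is an induced cycle of length at least four. A graph is *chordal* if it has no hole. Chordal Vertex Deletion (ChVD) is the case $k_2=k_3=0$ of Chordal Editing.

**Previous results.** Marx [14] proved that chordal deletion is fixed-parameter tractable. Cao and Marx [8] solved Chordal Editing in time $2^{O(k\log k)}n^{O(1)}$, and this has remained the best bound even for ChVD. In November 2026, Guillemot [11] stated the existence of a single-exponential algorithm for ChVD as open. He solved its disjoint compression version in time $(\ell+1)^{3k}n^{O(1)}$ when the chordal part has no induced path longer than $\ell$.

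Włodarczyk [17] gave a single-exponential algorithm for ChVD parameterized by treewidth. The case $k_1=k_2=0$ has single-exponential [6, 13] and subexponential [10] algorithms.

For Weighted ChVD, the best known approximation ratio is $O(\log^2 n)$ [2]. The unweighted problem also has a $\mathrm{poly}(\mathrm{opt})$-approximation [12]. A constant ratio was open; see [3].

**New results.**

**Theorem 1.** Chordal Editing can be solved deterministically in time $2^{O(k)}n^{O(1)}$ and polynomial space, where $k=k_1+k_2+k_3$.

**Theorem 2.** Weighted ChVD has a deterministic polynomial-time $O(1)$-approximation algorithm.

The constants are large, and we do not optimize them.

**Method.** A vertex order *violates* a triple $(x,v,y)$ if $v$ precedes both $x$ and $y$. Suppose $xvy$ is an induced path and an elimination order of the edited graph violates it. Then the solution contains one of six operations on these three vertices.

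We compute weights on triples so that **every** order violates a constant total weight (Theorem 7). Each weighted triple is either an induced path or represents a long chordal piece, called a *corridor*. We then show that the operations in corridors can be specified with $O(1)$ bits each, in an amortized sense.

**Borrowed ideas.** The weighting is analogous to degree-based sampling for Feedback Vertex Set [5]. Our hosts are a variant of the clique decompositions in [1, 7]. Orders whose later neighborhoods have bounded independence number are studied in [18]. Encoding triangulations by binary trees goes back to [6, 13]. The exchange step in Lemma 9 adapts the mixed-separator argument of [8]. Theorem 2 uses local ratio as in [4].

## 2. Preliminaries

We write $\alpha(G)$ for the independence number. *$C_4$-free* means having no induced 4-cycle. The empty set is a clique. We write $b(G)$ for the dimension over $\mathbb F_2$ of the cycle space of $G$ modulo the span of its triangles.

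Given a vertex order, $N^+(v)$ is the set of later neighbors of $v$. The order is a *perfect elimination order* (PEO) if every $N^+(v)$ is a clique. We use two standard facts.

* **(P1)** A graph is chordal if and only if it has a PEO. The PEO can be chosen to end with any prescribed clique.
* **(P2)** In a PEO, if all interior vertices of a path precede both ends, then the ends are adjacent. To see this, repeatedly bypass the earliest interior vertex.

**The core.** A vertex is *simplicial* if its neighborhood is a clique. Repeatedly deleting simplicial vertices always leaves the same set $\operatorname{core}(G)$: the largest set that induces a graph with no simplicial vertex. The core contains every hole, and it is empty exactly when $G$ is chordal.

The other vertices are *pendant*. A *peeling order* lists them in the order of deletion, followed by the core. By the argument for (P2), every component of $G-\operatorname{core}(G)$ has a clique as its neighborhood.

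A set $C$ is *removable* if $N(C)$ is a clique and $G[N[C]]$ is chordal. By (P1), such a set can be deleted one simplicial vertex at a time. In particular it avoids the core.

**Operations.** An *operation* deletes a vertex, deletes an edge, or adds an edge. In a set $\Omega$ of operations we require that no edge operation is incident with a deleted vertex. The result of applying $\Omega$ is $G\oplus\Omega$. A *solution* is a set $F$ within the three budgets such that $G\oplus F$ is chordal.

Let $\operatorname{cn}_G(\Omega)$ be the union of the sets $N_G(u)\cap N_G(v)$ over the edges $uv$ deleted by $\Omega$. Call $\Omega$ *rooted in $G$* if it can be listed so that each end of each edge operation lies in $\operatorname{core}(G)\cup\operatorname{cn}_G(\Omega')$, where $\Omega'$ is the set of preceding operations.

**Lemma 3.** If $\Omega$ is rooted in $G$, then $\operatorname{core}(G\oplus\Omega)\subseteq\operatorname{core}(G)\cup\operatorname{cn}_G(\Omega)$.

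*Proof.* Fix a peeling order of $G$, and let $R$ be the right-hand side. We show by induction along the list that $N^+(y)\subseteq R$ for every pendant $y\in R$.

Suppose $y$ first enters $R$ when $uv$ is deleted. Both $u$ and $v$ are already in $R$. Neither precedes $y$, since otherwise $y$ would already be in $R$. So $u$ and $v$ belong to the clique $N^+(y)$, whose other members are common neighbors of $u$ and $v$. This proves the claim.

Now let $y\notin R$. Its earlier neighbors are outside $R$, no edge operation is incident with it, and no edge inside $N^+(y)$ is deleted. Hence the vertices outside $R$ can still be peeled off in $G\oplus\Omega$. ∎

## 3. Hosts and dense subgraphs

A *host* of $G$ is a graph $\Gamma$ in which every node $t$ carries a clique $K_t$ of $G$, its *bag*. The *label* of an edge $e=tt'$ is $S_e=K_t\cap K_{t'}$. Let $\Gamma[Q]$ be the subgraph induced by the nodes whose bags contain $Q$. We require:

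* **(H1)** $\Gamma[Q]$ is nonempty and connected for every clique $Q$ of $G$.
* **(H2)** Every edge $e$ is a bridge of $\Gamma[S_e]$.
* **(H3)** $\Gamma$ has minimum degree at least two.

**Lemma 4.** A nonempty $C_4$-free graph without simplicial vertices has a host, and one can be computed in polynomial time.

*Proof.* A $C_4$-free graph has $O(n^2)$ maximal cliques [9], and maximal cliques can be listed with polynomial delay [16]. The complete graph on the maximal cliques satisfies (H1).

While some edge $e$ violates (H2), delete it. This preserves (H1), because every $\Gamma[Q]$ containing $e$ contains $\Gamma[S_e]$. At the end, a node of degree at most one would contain a vertex that occurs in no other bag. That vertex would be simplicial, so (H3) holds. ∎

Put $\mu=|E(\Gamma)|-|V(\Gamma)|+1\ge1$. The *branch nodes* are the nodes of degree at least three. If $\Gamma$ is a cycle, we declare one node to be a branch node. There are at most $2\mu$ branch nodes.

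The branch nodes divide $\Gamma$ into paths, possibly closed, which we call *tubes*. Write the bags along a tube as $K_0,\dots,K_m$.

A vertex is *local* to the tube if it occurs only in the tube's interior bags. By (H1), the indices at which a local vertex occurs form an interval. For any other vertex, they form the union of an initial and a final segment of $\{0,\dots,m\}$, either of which may be empty. A host is *thin* if every tube has at most six local vertices.

Set $L=656$.

**Lemma 5.** Given a graph $G$ with a thin host, one can find in polynomial time a nonempty induced subgraph $\Lambda$ with $|V(\Lambda)|\le L\,b(\Lambda)$.

*Proof.* A hole of length four or five is a valid output, so assume there is none.

*Step 1. We may assume that $G$ has an order with $\alpha(G[N^+(v)])\le3$ for all $v$.*

Call a nonempty set $W$ *clawed* if each of its vertices has three pairwise nonadjacent neighbors in $W$. Repeatedly delete a vertex whose current neighborhood has independence number at most two. This produces the required order if there is no clawed set, and finds a clawed set otherwise.

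In the second case, repeated use of the procedure gives an inclusion-minimal clawed set $W$. Choose $v\in W$, order $W\setminus\{v\}$ by the procedure, and put $v$ last. This is the required order for $G[W]$.

By Lemma 4, $G[W]$ has a host. This host has no local vertices. Indeed, a local vertex with an inclusion-minimal interval $[i,j]$ would have its neighborhood inside the two cliques $K_i$ and $K_j$. We may therefore replace $G$ by $G[W]$.

*Step 2. A lower bound on homology.*

For a clique $Z$, let $\operatorname{lk}(Z)$ be the graph induced by the vertices outside $Z$ that are adjacent to all of $Z$. We claim that
$$\sum_Z b(\operatorname{lk}(Z))\ge\mu. \tag{1}$$

Let $\mathcal C(Z)$ be the cycle space of $\Gamma[Z]$, and put $\mathcal C'(Z)=\sum_{y\in\operatorname{lk}(Z)}\mathcal C(Z+y)$. For each $y\in\operatorname{lk}(Z)$ fix a node $t_y$ of $\Gamma[Z+y]$.

For an edge $yy'$ of $\operatorname{lk}(Z)$, walk from $t_y$ inside $\Gamma[Z+y]$ to a node of $\Gamma[Z+y+y']$, and from there inside $\Gamma[Z+y']$ to $t_{y'}$. Let $\varphi(yy')$ be the edge vector of this walk modulo $\mathcal C'(Z)$. It does not depend on the chosen walk, because $\Gamma[Z+y+y']$ is connected.

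Extend $\varphi$ linearly. It maps the cycle space of $\operatorname{lk}(Z)$ into $\mathcal C(Z)/\mathcal C'(Z)$. It maps a triangle to zero, since all three walks can be routed through one node whose bag contains $Z$ and the triangle.

This map is onto. Take a cycle $e_1,\dots,e_r$ of $\Gamma[Z]$. By (H2), we can choose $y_i\in S_{e_i}\setminus Z$. Consecutive $y_i$ share a bag, so they are equal or adjacent. The resulting closed walk in $\operatorname{lk}(Z)$ is mapped to the class of the given cycle.

Thus $\dim\mathcal C(Z)/\mathcal C'(Z)\le b(\operatorname{lk}(Z))$. By downward induction on $Z$, lifts of bases of all these quotients span $\mathcal C(\emptyset)$. That space has dimension $\mu$, which proves (1).

*Step 3. Nets.*

Consider every component $A$ of every $\operatorname{lk}(Z)$ with $b(A)>0$. In $A$ choose a *net*: a maximal set of vertices at pairwise distance at least $164$ in $A$. Let $\nu(A)$ be its size.

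All such $A$ can be found in polynomial time. Each contains two vertices $u,v$ at distance at least three in $A$. Otherwise its cycle space would be generated by cycles of length at most five, and these are sums of triangles. The set $N(u)\cap N(v)$ is a clique that contains $Z$ and no vertex of $\operatorname{lk}(Z)$. Hence $Z=N(u)\cap N(v)$.

Suppose some $A$ has $\nu(A)\le b(A)$. Take a spanning forest of shortest paths to the net, and extend it to a spanning tree with $\nu(A)-1$ edges. Choose $b(A)$ further edges whose fundamental cycles are independent modulo triangles.

Let $\Lambda$ be induced by the forest paths from the ends of these at most $2b(A)$ edges to the net. It contains the chosen cycles, so $b(\Lambda)\ge b(A)$. It has at most $4\cdot164\,b(A)=L\,b(A)$ vertices, and we are done.

*Step 4. Some $A$ has $\nu(A)\le b(A)$.*

Suppose not. Then every net has at least two points, and by (1) the total number $\nu$ of net points exceeds $\mu$. Call $Z$ *active* if $b(\operatorname{lk}(Z))>0$. There are at most $\nu$ active cliques.

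Call $y\in\operatorname{lk}(Z)$ *anchored* if some branch bag contains $Z+y$. Among any eleven consecutive vertices of an induced path in $\operatorname{lk}(Z)$, one is anchored. Otherwise the eleven graphs $\Gamma[Z+y]$, of which consecutive ones intersect, all lie in the interior of a single tube. But the path has at most six vertices local to that tube and at most two vertices in each of its end bags.

From each net point take a geodesic of length $80$ in $\operatorname{lk}(Z)$. For $i=0,\dots,5$, select an anchored vertex in positions $14i,\dots,14i+10$. For fixed $Z$, the selected vertices have pairwise distance at least four in $\operatorname{lk}(Z)$.

Discard a selected vertex $y$ if its closed neighborhood in $\operatorname{lk}(Z)$ contains a vertex later than the first vertex $z$ of $Z$. For $Z=\emptyset$, discard nothing. The discarded vertices give pairwise nonadjacent members of $N^+(z)$, so at most three are discarded for each $Z$. At least $3\nu$ pairs $(Z,y)$ remain.

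Assign to each remaining pair a branch node whose bag contains $Z+y$. Since $y$ was not discarded, $Z$ is a final segment of this bag in the vertex order.

Call a remaining pair $(Z,y)$ *inner* if some active clique $Z'$ has $Z$ as a proper final segment and the last vertex of $Z'\setminus Z$ lies in $N[y]$. For an inner pair, choose $Z'$ inclusion-minimal. Then $Z$ is the longest proper active final segment of $Z'$. So $Z'$ determines $Z$. It also determines $y$, because the selected vertices have disjoint closed neighborhoods in $\operatorname{lk}(Z)$. Hence at most $\nu$ pairs are inner.

Suppose two distinct pairs $(Z,y)$ and $(Z',y')$ are assigned the same node. Then $Z\ne Z'$, since distinct selected vertices for the same clique are nonadjacent. Both cliques are final segments of the bag, so the pair with the smaller clique is inner.

Therefore at least $2\nu>2\mu$ non-inner pairs are assigned distinct branch nodes. This is a contradiction. ∎

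Set $\varepsilon=1/\bigl(575\,(24L)^2\bigr)$.

**Lemma 6.** Let $0<|V(\Lambda)|\le L\,b(\Lambda)$. In polynomial time one can put nonnegative weights of total at most $1$ on the induced three-vertex paths of $\Lambda$ so that every vertex order violates paths of total weight at least $\varepsilon$.

*Proof.* Repeatedly apply the first applicable rule below. Each rule preserves the hypothesis.

1. If $\Lambda$ is disconnected, pass to a component satisfying the hypothesis.
2. Delete a vertex whose neighborhood is empty or connected. Modulo triangles, every cycle can be rerouted to avoid this vertex, so $b$ does not decrease.
3. If $\Lambda$ is not a cycle and has a path of $L$ vertices of degree two, delete them. This decreases $b$ by at most one.

If the result is a cycle, it is a hole with at most $L$ vertices, and uniform weights work. Assume it is not a cycle.

Every neighborhood $N(v)$ now has $c(v)\ge2$ components. Form $\Lambda'$ by splitting each $v$ into $c(v)$ *copies*, each inheriting the edges from $v$ to one component. Every triangle of $\Lambda$ lifts to a triangle of $\Lambda'$. Hence induced three-vertex paths of $\Lambda'$ project to induced three-vertex paths of $\Lambda$.

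Partition the copies into *groups* as follows. Each component of $\Lambda'$ has at least two vertices, and a two-vertex component is one group. The vertices of any connected graph can be listed so that consecutive ones have distance at most three [15]. (Traverse a spanning tree depth-first, listing even-depth vertices on entry and odd-depth vertices on exit.) Cut the list of each larger component into consecutive groups of three to five. Members of a group are then at distance at most $12$.

Call a copy *special* if its group has at least three members or its vertex has at least three copies. Let $h$ be the number of copies and $q$ the number of special copies.

At least half the copies of a vertex of degree at least three are special. So such vertices have at most $2q$ copies altogether. Each maximal path of degree-two vertices has fewer than $L$ vertices and attaches to one of these copies, and different paths use different copies. Thus $h\le4Lq$.

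Fix an order of $V(\Lambda)$, and order the copies accordingly, breaking ties arbitrarily. A copy is *low* if it is not last in its group. Let $\lambda(v)$ be the number of low copies of $v$. Writing $v_x$ for the vertex of a copy $x$, we have
$$\sum_v(\lambda(v)-1)=\sum_x\Bigl(1-\frac1{|\text{group of }x|}-\frac1{c(v_x)}\Bigr)\ge\frac q6\ge\frac h{24L}.$$

Consider the following experiment, which does not depend on the order.

* Choose a uniformly random copy $x$, and then a uniformly random copy $x'$ of the same vertex $v$.
* Choose $y$ and $y'$ uniformly from the groups of $x$ and $x'$. Abort if $x=x'$, $y=x$ or $y'=x'$.
* Project fixed shortest paths from $y$ to $x$ and from $x'$ to $y'$, and join them at $v$.
* Output a uniformly random triple of consecutive vertices of this walk.

The walk has at most $23$ such triples, and each is an induced path. By Cauchy–Schwarz and $\sum_v c(v)=h$, the probability that $x$ and $x'$ are distinct and both low is
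$$\frac1h\sum_v\frac{\lambda(v)(\lambda(v)-1)}{c(v)}\ge\frac1{h^2}\Bigl(\sum_v\max\{\lambda(v)-1,0\}\Bigr)^2\ge\frac1{(24L)^2}.$$

Given this event, $y$ and $y'$ are last in their groups with probability at least $1/25$. In that case neither end of the walk precedes $v$. The earliest vertex of the walk then occurs in an interior position, so some triple is violated. The output probabilities are the required weights. ∎

## 4. Corridors and tests

Let $G$ be $C_4$-free and not chordal. Compute a host $\Gamma$ of $G[\operatorname{core}(G)]$. We turn the core into a graph $G^*$ with a thin host.

Consider a tube $K_0,\dots,K_m$ and put $Z=\bigcap_iK_i$. A *run* of a vertex outside $Z$ is a maximal interval of indices whose bags contain that vertex. A run *covers* an edge of the tube if it contains both indices of the edge. There are three cases.

* **(T1) Some label on the tube equals $Z$.** Delete all its local vertices.
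* **(T2) At most eight runs cover all its edges.** Fix such a cover, and delete the local vertices it does not use. At most six remain, since the runs covering the first and last edges are distinct and belong to nonlocal vertices.
* **(T3) Neither holds.** We call the tube *long* and treat it as follows.

Put $r_0=0$. For $i=1,\dots,4$, choose a run containing $r_{i-1}$ with the largest right end $r_i$, and let $p_i$ be its vertex. Define $q_1,\dots,q_4$, with left ends $l_1,\dots,l_4$, symmetrically from $m$. Since neither (T1) nor (T2) holds,
$$0<r_1<r_2<r_3<r_4<l_4<l_3<l_2<l_1<m.$$
For $r_1<i<l_1$, all vertices of $K_i\setminus Z$ are local. By the greedy choice, the interval of $p_4$ starts after $r_2$, and that of $q_4$ ends before $l_2$.

Delete all local vertices except $p_2,p_3,p_4,q_2,q_3,q_4$, and add a *virtual edge* $p_4q_4$. In the resulting graph $G^*$,
$$N(p_4)=Z\cup\{p_3,q_4\},\qquad N(q_4)=Z\cup\{q_3,p_4\}. \tag{2}$$

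Restrict all bags to $V(G^*)$. In each long tube, also add $p_4$ to the bags with $r_4<i\le l_4$. The new bags are cliques. Property (H1) is unchanged for cliques containing no $p_4$. For the other cliques it follows from (2), because their nodes form an interval of the tube.

To check (H2), suppose an edge $e$ lies on a cycle all of whose bags contain its new label. The cycle contains the entire tube of $e$, so this label is $Z$. In cases (T2) and (T3), every new label is larger than $Z$. In case (T1), the cycle lies in the original $\Gamma[Z]$ and contains an edge with original label $Z$, contradicting (H2) for the original host. So $G^*$ has a thin host.

**Corridors.** We return to $G$ and the original bags. For a long tube, put $a=r_3$, $c=l_3$ and
$$U=\bigcup_{a\le i\le c}K_i\setminus Z.$$
Its *corridor* $D$ consists of $U$ and all components $C$ of $G-\operatorname{core}(G)$ such that $N(C)$ meets $U$ and is contained in some $K_i$ with $a\le i\le c$. Its *interior* is $I=D\setminus(K_a\cup K_c)$.

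The corridor has two *corridor tests*, $(p_3,p_4,q_4)$ and $(q_3,q_4,p_4)$. When discussing one of them, we write it as $(s,s',t)$ and orient the tube so that it is the first. Thus $s\in K_a$ and $t\in K_c$. Corridors have the following properties.

* **(D1)** Distinct corridors are disjoint, and no corridor meets the set $Z$ of any tube.
* **(D2)** $G[D\cup Z]$ is chordal, and $N_G(I)\subseteq K_a\cup K_c$.
* **(D3)** $G[D]$ has a tree decomposition $\mathcal T$ into cliques that contains a *main path* $a,\dots,c$ with bags $K_i\setminus Z$.
* **(D4)** $G[D]$ has a PEO $\pi$ in which the pendant vertices of $G$ come first, $t$ is last, and $s'$ is the last neighbor of $s$.

Property (D1) holds because $U$ consists of local vertices. The graph $G[U]$ is an interval graph, and the clique $Z$ is completely adjacent to it. Adding the pendant vertices in reverse peeling order gives the chordality in (D2) and the decomposition in (D3).

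A vertex of $U\cap I$ occurs only strictly between $a$ and $c$. Every core clique containing it therefore lies in one of those bags. This includes the neighborhood of any adjacent pendant component, and the rest of (D2) follows.

For (D4), list the pendant vertices in peeling order. Then list $U$ by right endpoints, truncated at $c$, putting $s'$ and $t$ last among their respective ties.

An *ordinary test* is an induced three-vertex path in the core of $G$.

**Theorem 7.** Let $G$ be $C_4$-free and not chordal. In polynomial time one can put nonnegative weights of total at most $1$ on its ordinary tests and corridor tests so that every order of $V(G)$ violates tests of total weight at least $\varepsilon$.

*Proof.* Apply Lemma 5 to $G^*$, and Lemma 6 to the resulting subgraph. An induced three-vertex path of $G^*$ without a virtual edge is an ordinary test. By (2), one with a virtual edge is a corridor test, up to reversal. ∎

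## 5. Finding operations in a corridor

We describe procedures that read *advice bits*. We specify the correct advice for a fixed solution, and later try all advice strings. To *reveal* an operation is to tell the procedure that it belongs to this solution. Numbers are written in unary.

Fix a solution $F$ and put $H=G\oplus F$. A vertex *survives* if $F$ does not delete it. Fix a corridor test $(s,s',t)$ for which $s$ and $t$ survive.

Let $D'$ be the graph obtained from $G[D]$ by applying only the deletions of $F$. The test is *open* if $s$ and $t$ are connected in $D'$, and *blocked* otherwise.

**Lemma 8.** Suppose the test is open and is violated by an order $\sigma$ of $V(G)$ that restricts to a PEO of $H$. Then a polynomial-time procedure finds a nonempty rooted set $\Omega\subseteq F$ of operations inside $D$, using $O(|\Omega|)$ advice bits.

*Proof.* Among the shortest $s$–$t$ paths in $D'$, choose $P=x_0x_1\cdots$ with the largest sum of positions in $\pi$.

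Given an order, a *span* is a pair of vertices of $P$ such that all vertices between them on $P$ precede both. A span is *long* if there is a vertex between its ends. The latest such vertex is its *apex*, which divides it into two spans. Spans do not cross, so any $d$ vertices support at most $2d$ spans.

**Claim.** For any $j\ge1$, we can identify $x_0,\dots,x_j$ and reveal a rooted set $\Omega_0\subseteq F$ using $O(j+|\Omega_0|)$ bits. Each identified vertex lies in $\operatorname{core}(G)\cup\operatorname{cn}_G(\Omega_0)$. If $x_1\ne s'$, then $\Omega_0\ne\emptyset$.

In the proof of the claim, all comparisons refer to $\pi$. A *record* is a vertex of $P$ that is later than all its predecessors on $P$. Let the records be $u_0=s,u_1,\dots,t$. They lie in $U$, and consecutive records form a span. By (P2), every span is an edge of $G$. Since $P$ is induced in $D'$, every long span is deleted by $F$.

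We identify vertices by *scans*. A scan goes through a list in decreasing order, and the advice says whether each entry is the target, a deleted vertex, or a survivor to be skipped. Deleted vertices are revealed and omitted from later lists. There are two kinds of scan.

* To find $u_{i+1}$, scan the neighbors of $u_i$ in $G[D]$.
* To find the apex of a long span $(u,v)$, first reveal the deletion of $uv$. Then scan the common neighbors of $u$ and $v$ in $G[D]$.

After finding a record, fill in the path leading to it by recursive apex scans, using one bit per span to say whether it is long. Stop at the first record at or beyond $x_j$ whose scan skipped no survivor. Such a record exists because $t$ is last in $\pi$.

Suppose a scan skips a survivor $y$. We associate a pair $(u,v)$ with the scan. For an apex scan, it is the span. For the scan that finds $u_{i+1}$, it is $(u_i,u_{i+2})$; the stopping rule ensures that $u_{i+2}$ exists and is identified. In this second case, the PEO property at $u_i$ shows that $y$ is adjacent to $u_{i+1}$. The PEO property at $u_{i+1}$ then shows that $y$ is equal or adjacent to $u_{i+2}$.

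In both cases, $F$ deletes an edge from $y$ to $u$ or to $v$. If $y=v$, this holds because $P$ is induced in $D'$. Otherwise, if both edges survived, rerouting through $uyv$ would either shorten $P$ or replace the target of the scan by the later vertex $y$. Two further bits reveal which of these edges are deleted.

We now count skips. Fix a skipped survivor $y$, and let $d_y$ be the number of distinct ends of its associated pairs. It is skipped at most $3d_y$ times: at most $2d_y$ times for spans and at most $d_y$ times for record pairs.

Since $P$ is shortest, at most three of its vertices lie in $N_{D'}[y]$. So at least $\max\{1,d_y-3\}\ge d_y/4$ revealed edges are incident with $y$. Summing over $y$, survivors are skipped at most $24|\Omega_0|$ times.

Each apex is paid for by its deleted span. Each record beyond $x_j$, except the last one found, is paid for by a skip. This gives the bound $O(j+|\Omega_0|)$.

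All vertices met in record scans lie in the core. All vertices met in apex scans are common neighbors of the ends of an edge already revealed. Hence $\Omega_0$ is rooted, and the identified vertices lie where claimed.

Finally, the first scan starts with $s'$. If $x_1\ne s'$, then either this scan passes over $s'$ or the span $(s,s')$ is long. In both cases an operation is revealed. This proves the claim.

If $x_1\ne s'$, the claim with $j=1$ proves the lemma. Otherwise let $j\ge2$ be least such that $x_j$ is later than $x_1$ in $\sigma$. It exists because the test is violated, and $(x_0,x_j)$ is a span for $\sigma$.

Apply the claim with this $j$. Splitting the $\sigma$-span recursively at apexes gives $j-1$ long spans. They are described by a binary tree, which takes $O(j)$ bits. By (P2), each is an edge of $H$. None is an edge of $D'$, so each is an edge added by $F$. Adding these $j-1$ operations to $\Omega_0$ gives the required set. ∎

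Let $a\le i<j\le c$. A set $\Omega$ of deletions inside $D$ *severs* $(i,j)$ if

* every deleted edge joins two different components of $G[D]\oplus\Omega$, and
* no component of $G[D]\oplus\Omega$ meets both $K_i$ and $K_j$.

The definition has the following consequence.

**(S)** Suppose $\Omega$ severs $(i,j)$, and $J\subseteq D$ satisfies $N_G(J)\subseteq K_i\cup K_j$. Let $C$ be a component of what remains of $J$ in $G\oplus\Omega$. Then, in $G\oplus\Omega$, the set $N(C)$ lies in $K_i$ or in $K_j$, and $N[C]$ induces the same graph as it does in $G$. In particular, $C$ is removable.

Indeed, $N[C]\setminus Z$ lies in a single component of $G[D]\oplus\Omega$, and $G[D\cup Z]$ is chordal.

**Lemma 9.** Suppose the test is blocked. Let $X$ contain every vertex of $D$ that is an end of an edge operation of $F$. A procedure using time $2^{O(k)}n^{O(1)}$ and polynomial space finds a nonempty rooted set $\Omega$ of deletions inside $D$. It uses $O(|\Omega|+d)$ advice bits, and:

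1. There is a solution $F^*$ with $\Omega\subseteq F^*\subseteq F\cup\Omega$ that differs from $F$ only in operations involving a vertex of $D$.
2. Either $d=0$, or $\Omega$ severs $(a,c)$ and $d=\alpha(G[X\cap U\cap I])$.

*Proof.* We first choose disjoint sets $A\ni s$ and $B\ni t$ of survivors, each connected in $G[D]$, with two properties: $F$ deletes all $A$–$B$ edges, and $A\cup B$ contains all its surviving neighbors in $D$.

To do so, consider the subgraph of $G[D]$ induced by the survivors. If $s$ and $t$ are in different components, take those components. Otherwise take a minimal set of deleted edges separating $s$ from $t$. It divides their component into two connected parts, which we take as $A$ and $B$.

The nodes of $\mathcal T$ whose bags meet $A$ form a subtree $\mathcal T_A$, and similarly for $\mathcal T_B$. Call the nodes of the subtree $\Sigma=\mathcal T_A\cap\mathcal T_B$ *split*.

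For a main node $i$, let $Y_i$ be the set of survivors in $K_i\setminus Z$. Call $i$ an *$A$-node* if $\emptyset\ne Y_i\subseteq A$, and define $B$-nodes similarly. Since $a\in\mathcal T_A$, every $A$-node precedes every $B$-node.

*Basic cuts.* We use two kinds of subsets of $F$.

If $(K_h\cap K_{h+1})\setminus Z$ contains no survivor, deleting this set is a *basic cut*. It is nonempty because the tube is long, and it severs $(i,j)$ whenever $i\le h<j$.

The second kind is obtained by *expansion* from a split main node. For each new vertex of the current bag, ask whether it is in $A$, in $B$, or deleted. Continue to every neighboring node whose intersection with the current bag meets both $A$ and $B$. Since $A$ and $B$ are connected, this explores exactly $\Sigma$.

The resulting basic cut $\Delta$ consists of all $A$–$B$ edges and all deleted vertices in bags of $\Sigma$. Every queried vertex is deleted or is an end of such an edge, so the expansion costs $O(|\Delta|)$ bits. The set $\Delta$ is rooted: the first bag lies in the core, and each subsequent bag contains an edge already revealed.

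This cut severs $(i,j)$ for every $A$-node $i$ and $B$-node $j$. To see this, note that no component of $\mathcal T-\Sigma$ meets both $\mathcal T_A$ and $\mathcal T_B$. A vertex outside $A\cup B$ that is not deleted by $\Delta$ occurs in just one such component. Put it on the side of $B$ if that component meets $\mathcal T_B$, and on the side of $A$ otherwise. The only edges between the two sides are the $A$–$B$ edges, and the bags at $i$ and $j$ are on opposite sides.

If $a$ or $c$ is split, expand from it and finish with $\Omega=\Delta$, $F^*=F$ and $d=0$. From now on, $a$ is an $A$-node and $c$ is a $B$-node.

*Two walks.* Call a main node $i$ *good* if the survivors in $K_i$ form a clique of $H$. Starting with $i=a$, repeat the following step.

Scan $K_i\setminus Z$ in decreasing order of right endpoints until the first survivor $p$ is found. Reveal the deleted vertices encountered, omitting those already revealed. Since $p\in A$, its interval ends before $c$. Let $i'$ be the node just after this interval. The advice selects one of three cases.

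* **$i'$ is not an $A$-node.** Then either $(K_{i'-1}\cap K_{i'})\setminus Z$ has no survivor, or one of $i'-1$ and $i'$ is split. Reveal the corresponding basic cut and stop.
* **$i'$ is an $A$-node and $i$ is good.** Stop with the pair $(i,i')$.
* **Otherwise,** continue from $i'$.

If this walk finds no basic cut, perform the symmetric walk from $c$, using $B$. It finds a basic cut or stops with $B$-nodes $j'<j$, where $j$ is good. Let $V_0$ be the set of vertex deletions revealed in the scans of both walks.

Put $d=\alpha(G[X\cap U\cap I])$. We show that each walk has $O(d+1)$ steps. Let the left walk visit $i_0<i_1<\cdots$. The sets $Y_{i_g}$ with $g\ge1$ are nonempty subsets of $U\cap I$. By the choice of $p$, these sets are disjoint, and two of them are nonadjacent if their indices differ by at least two. Every visited node except possibly the last is not good.

If $F$ deletes no edge inside $Z$, then $Y_i$ meets $X$ at every node $i$ that is not good. Suppose instead that $F$ deletes an edge $zz'$ inside $Z$. Then the survivors in $U\setminus X$ form a clique, since two nonadjacent ones would form a hole of $H$ with $z$ and $z'$.

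In both cases, all but a constant number of the sets $Y_{i_g}$ meet $X$. Choosing a vertex of $X$ from every second such set gives an independent set. So there are at most $2d+O(1)$ steps, and the two walks cost $O(|V_0|+d+1)$ bits, apart from any expansion.

If a walk finds a basic cut $\Delta$, finish with $\Omega=V_0\cup\Delta$ and $F^*=F$.

*Exchange.* Otherwise we have $i<i'<j'<j$, with $i$ and $j$ good. The scans ensure that $V_0$ deletes all of $(K_i\cap K_{i'})\setminus Z$ and $(K_j\cap K_{j'})\setminus Z$.

Let $J$ consist of the vertices that occur only in the component of $\mathcal T-\{i,j\}$ containing $i'$. Then $J\subseteq I$ and $N_G(J)\subseteq K_i\cup K_j$.

Let $h$ be the last main node in $\mathcal T_A$, so $i'\le h<j'$. Either $(K_h\cap K_{h+1})\setminus Z$ has no survivor, or $h$ is split. In the latter case $\Sigma$ contains $h$ and avoids $i'$ and $j'$. In both cases we obtain a basic cut $\Delta\subseteq F$ that severs $(i,j)$. Every vertex involved in $\Delta$ lies in $J$ or is deleted by $V_0$.

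The advice supplies only the numbers of vertex deletions and edge deletions in $V_0\cup\Delta$. The procedure enumerates all sets $(K_g\cap K_{g+1})\setminus Z$ on the main path. It also enumerates all expansions from main nodes, with arbitrary answers and at most $2k$ queried vertices. This gives $2^{O(k)}n^{O(1)}$ rooted candidates $\Delta'$.

It takes the first candidate for which $\Omega=V_0\cup\Delta'$ is a valid set of operations such that

* $\Omega$ has the two specified sizes,
* $\Omega$ severs $(i,j)$, and
* $\Omega\setminus V_0$ involves only vertices of $J$.

Such a candidate exists, since $\Delta$ qualifies. The set $\Omega$ also severs $(a,c)$, because a connected subset of $D$ meeting $K_a$ and $K_c$ meets both $K_i$ and $K_j$.

Let $F^*$ consist of $\Omega$ and the operations of $F$ that involve no vertex of $J$. Then $F^*\subseteq\Omega\cup\bigl(F\setminus(V_0\cup\Delta)\bigr)$, so $F^*$ respects all three budgets. Moreover, $(G\oplus F^*)-J=H-J$ is chordal.

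By (S), every component of what remains of $J$ is attached only to survivors in $K_i$ or only to survivors in $K_j$. These are cliques of $H$, because $i$ and $j$ are good. So each such component is removable in $G\oplus F^*$. Hence $G\oplus F^*$ is chordal. ∎

## 6. Proof of Theorem 1

We give a procedure that finds a solution from $O(k)$ correct advice bits, whenever a solution exists. It applies operations to the current graph and decreases the corresponding budgets.

**Cleaning.** While there is an induced 4-cycle, every solution contains one of the ten operations on its vertices. Reveal and apply such an operation, at a cost of $O(1)$ bits. We begin by cleaning, and then work in rounds.

**A round.** Let the current graph $G$ be $C_4$-free and not chordal. Let $F$ be a solution for the remaining budgets, and let $X$ be the set of ends of its edge operations. Extend a PEO of $G\oplus F$ to an order $\sigma$ of $V(G)$.

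Compute the weights of Theorem 7 and transfer them to *objects*, which are operations and corridors.

* An ordinary test $(x,v,y)$ gives its weight to each of six operations: deleting $x$, $v$, $y$, $xv$ or $vy$, and adding $xy$.
* A corridor test $(s,s',t)$ gives its weight to its corridor, to the deletion of $s$, and to the deletion of $t$.

An operation is *hit* if it belongs to $F$. A corridor is *hit* if one of its tests is violated by $\sigma$ and has surviving ends. Every violated test gives its weight to a hit object. Thus the total object weight is at most $6$, and the hit objects have weight at least $\varepsilon$.

List the objects of positive weight as $w_1\ge\dots\ge w_r$, and put $w_{r+1}=0$. Let $h_j$ be the number of hit objects among the first $j$. Then
$$\sum_{j=1}^r(w_j-w_{j+1})\Bigl(h_j-\frac{\varepsilon j}{6}\Bigr)=\sum_{i\text{ hit}}w_i-\frac\varepsilon6\sum_iw_i\ge0.$$
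So $h_j\ge\varepsilon j/6$ for some $j\ge1$.

There are three kinds of hit objects: operations, corridors hit through an open test, and corridors hit through a blocked test. One kind has at least $\varepsilon j/18$ members among the first $j$ objects. The advice specifies $j$, this kind, these members, and the relevant test of each selected corridor. This takes $O(j)$ bits, hence $O(1)$ bits per selected object.

Selected operations are revealed directly. For open tests we use Lemma 8. For blocked tests we use Lemma 9 successively, replacing $F$ by $F^*$ each time. By (D1) and Lemma 9(1), the other selected tests remain blocked, and the original set $X$ remains valid for them.

Each selected object contributes at least one operation, and these contributions are disjoint. Their union $\Omega_1$ is rooted in $G$. It is contained in a solution $F^*\subseteq F\cup\Omega_1$, where $F$ again denotes the solution at the start of the round.

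Put $G_1=G\oplus\Omega_1$. Clean $G_1$ using operations $\Omega_2\subseteq F^*\setminus\Omega_1$. Every hole lies in the current core, so induction with Lemma 3 shows that $\Omega_2$ is rooted in $G_1$.

The round ends with the $C_4$-free graph $G^+=G_1\oplus\Omega_2$ and its solution
$$F^+=F^*\setminus(\Omega_1\cup\Omega_2)\subseteq F.$$
Let $\rho=|\Omega_1|+|\Omega_2|\ge1$, and let $\delta$ be the sum of the values $d$ in the uses of Lemma 9. The round reads $O(\rho+\delta)$ bits.

**Amortization.** Define
$$\psi(G,F)=\alpha\bigl(G[\operatorname{core}(G)\cap X]\bigr).$$
We claim that
$$\psi(G^+,F^+)\le\psi(G,F)+6\rho-\delta. \tag{3}$$

Consider the selected corridors with $d>0$. There are at most $\rho$ of them, and each was severed between its end bags. Let $W$ be $\operatorname{core}(G)$ minus their interiors. By (S), these interiors avoid $\operatorname{core}(G_1)$. Two applications of Lemma 3 give
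$$\operatorname{core}(G^+)\subseteq W\cup M,\qquad M=\operatorname{cn}_G(\Omega_1)\cup\operatorname{cn}_{G_1}(\Omega_2).$$
We make three estimates.

1. **An independent set of $G^+$ has at most $3\rho$ vertices in $M$.** At most $2\rho$ of them are ends of edge operations of this round. Each of the others is still a common neighbor of the ends of some deleted edge. Since $G^+$ is $C_4$-free, each deleted edge accounts for at most one of them.

2. **An independent set of $G^+$ has at most $\alpha(G[W\cap X])+\rho$ vertices in $W\cap X$.** Each operation increases an independence number by at most one.

3. **$\alpha(G[W\cap X])\le\psi(G,F)+2\rho-\delta$.** Take a maximum independent set of $G[W\cap X]$. For each corridor under consideration, remove the at most two vertices in $K_a\cup K_c$, and insert $d$ independent vertices from $X\cap U\cap I$. By (D1) and (D2), the result is independent. It lies in $\operatorname{core}(G)\cap X$.

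The ends of the edge operations of $F^+$ lie in $X$, so these estimates prove (3).

Over all rounds, $\sum\rho\le k$. Initially $\psi\le2k$, and $\psi$ is never negative. Summing (3) gives $\sum\delta\le8k$. Hence the procedure reads at most $Ck$ bits for an absolute constant $C$.

Run the procedure on every string of $Ck$ bits. Abort a run if its advice is exhausted or malformed, if a round applies no operation, or if a budget is exceeded. Each run takes time $2^{O(k)}n^{O(1)}$ and polynomial space.

If a run reaches a chordal graph, the net effect of its operations is a solution. If a solution exists, the run with the correct advice reaches a chordal graph. ∎

## 7. Proof of Theorem 2

A *deletion set* is a vertex set $X$ such that $G-X$ is chordal.

**Lemma 10.** For a non-chordal graph $G$, one can compute in polynomial time vertex weights $w'\ge0$ such that $w'(X)\ge\varepsilon$ for every deletion set $X$, and $w'(X)\le8$ for every inclusion-minimal one.

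*Proof.* If $G$ has an induced 4-cycle, use its indicator function. Otherwise apply Theorem 7.

Associate an induced path with each test. For an ordinary test, take the test itself. For a corridor test, take a shortest $s$–$t$ path in $G[U]$ that starts with $ss'$. One exists because $s'$ reaches farthest to the right among the neighbors of $s$. Let $w'(v)$ be the total weight of the tests whose paths contain $v$.

Let $X$ be a deletion set, and extend a PEO of $G-X$ to $V(G)$. On the path of a violated test, the earliest vertex is an interior vertex. Such an induced path cannot lie in $G-X$. Hence $w'(X)\ge\varepsilon$.

Now let $X$ be minimal. It suffices to show that $X$ contains at most eight vertices of each corridor path.

For $v\in X\cap U\cap I$, there is a hole $C_v$ that meets $X$ only in $v$. It lies in the core and is not contained in the chordal graph $G[D\cup Z]$. Take its maximal subpath in $I$ containing $v$, and extend this subpath by one vertex at each end. The new ends lie in $K_a\cup K_c$ and are distinct and nonadjacent. We therefore obtain a path $Q_v$ in $G[U]$ from $K_a\setminus Z$ to $K_c\setminus Z$.

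Suppose $v,v'\in X\cap U\cap I$ are distinct and nonadjacent, and $v$ has distance at least three from $K_a\setminus Z$ in $G[U]$. Let $u$ be the end of $Q_v$ in $K_a$.

The vertices of $Q_{v'}$ whose intervals meet the interval of $v$ form a connected set that covers this interval. This set avoids both $X$ and $N[u]$. Use it to bypass $v$ on $C_v$. The two neighbors of $u$ on $C_v$ are then joined in $G-X$ by a path whose interior avoids $N[u]$. This gives a hole in $G-X$, a contradiction.

Consequently, after omitting the first four vertices of the corridor path and its at most two vertices in $K_c$, its remaining vertices in $X$ are pairwise adjacent. There are at most two of them, so there are at most eight in total. ∎

Given nonnegative weights $w$, compute a minimal deletion set recursively.

* If $G$ is chordal, return the empty set.
* If some vertex $v$ has weight zero, recurse on $G-v$. Add $v$ to the result only if this is needed to obtain a deletion set of $G$.
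* Otherwise compute $w'$ by Lemma 10. Take the largest $\lambda$ with $w-\lambda w'\ge0$, and recurse with the weights $w-\lambda w'$.

The third case creates a vertex of weight zero, so the recursion has depth $O(n)$. Each case returns an inclusion-minimal deletion set.

We show by induction that the ratio is at most $8/\varepsilon$. This is immediate in the first two cases. In the third, the returned set is $(8/\varepsilon)$-approximate for $w-\lambda w'$ by induction and for $\lambda w'$ by Lemma 10. It is therefore $(8/\varepsilon)$-approximate for their sum $w$. ∎
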